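\documentclass[11pt]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}

\title{The sharp exponent for the quotient set of a planar distance set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be a set of $n$ points in the Euclidean plane, and let $\Delta(E)$ be its set of squared distances. We prove that
$$\left|\frac{\Delta(E)}{\Delta(E)}\right|\ge n^2e^{-C\sqrt{\log n}},$$
and that every product or quotient of $k$ copies of $\Delta(E)$ has at least $n^ke^{-C_k\sqrt{\log n}}$ elements. The square grid shows that the exponent is best possible for each $k$. The result holds over every field of characteristic zero, for sets with no two points at distance zero. In odd characteristic it holds after division by $\sigma^k$, where $\sigma$ is the largest number of points of $E$ in a similar copy of a plane over a finite field. Thus finite fields are the only obstruction.
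\end{abstract}
\maketitle

\section{Introduction}

For a field $\mathbb F$ and a finite set $E\subset\mathbb F^2$, write $\|x\|=x_1^2+x_2^2$ and
$$\Delta(E)=\{\|x-y\|:x,y\in E\},\qquad \Delta_x(E)=\{\|x-y\|:y\in E,\ y\ne x\}.$$
Erd\H os \cite{E46} asked how small $\Delta(E)$ can be when $E\subset\mathbb R^2$ has $n$ points. Guth and Katz \cite{GK} proved that $|\Delta(E)|\gg n/\log n$, and a recent preprint of OpenAI \cite{OAI} shows that $|\Delta_x(E)|\ge n^{1-o(1)}$ for almost every $x\in E$. The finite field problem goes back to Bourgain, Katz and Tao \cite{BKT} and to Iosevich and Rudnev \cite{IR}. Over prime fields it has now been solved, up to logarithmic factors, by Pham, Shen, Tran and Xue \cite{PSTX}.

Iosevich, Koh and Parshall \cite{IKP} considered the quotient set
$$\frac{\Delta(E)}{\Delta(E)}=\left\{\frac ab: a,b\in\Delta(E),\ b\neq0\right\}.$$
In the plane, their theorem says that this set is all of $\mathbb F_q$ when $E\subset\mathbb F_q^2$ and $|E|\ge 9q$. A plane over a subfield shows that the exponent cannot be lowered. Further results on quotient and product sets of distances over finite fields are in \cite{PS,IKR}. The subfield example works because its distances are closed under multiplication and division. This raises the question of how much multiplicative structure a distance set can have for any other reason. If it has none, then $n$ points should determine about $n^2$ ratios of distances, and about $n^k$ products of $k$ distances.

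For collinear real points this is a question about products of a difference set $A-A$. Roche-Newton and Rudnev \cite{RR} obtained the exponent $2$ for two factors. Balog, Roche-Newton and Zhelezov \cite{BRZ} obtained the exponent $17/8$ for three factors, and conjectured that the exponent tends to infinity with the number of factors. For general planar sets we know of no earlier bound with the correct exponent for any $k\ge2$.

In this paper we determine the exponent for every $k$. Call $E\subset \mathbb F^2$ \emph{admissible} if $\|x-y\|\ne0$ for all distinct $x,y\in E$. Every set is admissible when $-1$ is not a square in $\mathbb F$, and in particular when $\mathbb F=\mathbb R$. Products of sets are taken elementwise, and $X^{-1}=\{1/a:a\in X\}$.

\begin{theorem}\label{main}
For every $k\ge1$ there are constants $c_k,C_k>0$ with the following property. Let $\mathbb F$ have characteristic zero, let $E_1,\dots,E_k\subset\mathbb F^2$ be admissible with $2\le|E_i|\le n$, and let $e_1,\dots,e_k\in\{1,-1\}$. Then
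$$\left|\Delta_{x_1}(E_1)^{e_1}\cdots\Delta_{x_k}(E_k)^{e_k}\right|\ge e^{-C_k\sqrt{\log n}}\,|E_1|\cdots|E_k|$$
for at least a proportion $c_k$ of the tuples $(x_1,\dots,x_k)\in E_1\times\dots\times E_k$. In particular, if $E\subset\mathbb R^2$ has $n\geq2$ points, then
$$\left|\frac{\Delta(E)}{\Delta(E)}\right|,\ |\Delta(E)\cdot\Delta(E)|\ \ge\ n^2e^{-C_2\sqrt{\log n}}.$$
\end{theorem}

Now let $\mathbb F$ have odd characteristic $p$. A \emph{similarity} is an invertible affine map of $\overline{\mathbb F}{}^2$ that multiplies all distances by one constant. Let $\sigma(E)$ be the largest number of points of $E$ in the image of $\overline{\mathbb F}{}_p^2$ under a similarity. For example, $\sigma(E)\le q^2$ for all admissible sets over $\mathbb F_q(t)$ or $\mathbb F_q((t))$.

\begin{theorem}\label{mainp}
Let $\mathbb F$ have odd characteristic, and let $E_i$ and $e_i$ be as in Theorem \ref{main}. If $\sigma(E_i)\le\sigma$ for all $i$, then
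$$\left|\Delta_{x_1}(E_1)^{e_1}\cdots\Delta_{x_k}(E_k)^{e_k}\right|\ge \sigma^{-k}e^{-C_k\sqrt{\log n}}\,|E_1|\cdots|E_k|$$
for at least a proportion $c_k$ of the tuples $(x_1,\dots,x_k)$. The constants depend only on $k$.
\end{theorem}

We record two consequences. The first says that a distance set expands every set of polynomial size by a factor $n^{1-o(1)}$. The second gives the conjecture of \cite{BRZ} with the optimal exponent.

\begin{corollary}\label{cor}
(i) Let $c,\varepsilon>0$, and let $n$ be large in terms of $c$ and $\varepsilon$. If $E\subset\mathbb C^2$ is admissible with $|E|=n$, and $X\subset\mathbb C^*$ has $|X|\le n^c$, then $|X\cdot\Delta(E)|\ge n^{1-\varepsilon}|X|$. In particular $|\Delta(E)/\Delta(E)|\ge n^{1-\varepsilon}|\Delta(E)|$ for large $n$.

(ii) If $A\subset\mathbb C$ has $n\ge2$ elements, there are $a_1,\dots,a_k\in A$ with
$$|(A-a_1)\cdots(A-a_k)|\ge n^ke^{-C_k\sqrt{\log n}}.$$
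\end{corollary}

The starting point of the proof comes from \cite{OAI}. That paper factors the distance into two coordinate differences, passes to a number field, converts the product formula into an identity for cells containing two given points, and derives a variance bound on an extremal configuration. We use versions of all these ideas, with full proofs. The rest of the argument in \cite{OAI} relies on the fact that a level set of one distance is the graph of a M\"obius map. A level set of a product of $k\geq2$ distances is a hypersurface in $\mathbb F^{2k}$ and has no such structure. We instead single out one factor, treat the others as independent noise, and show that noise of bounded relative size cannot hide the valuations of that factor. For $k=1$, Theorem \ref{main} gives an explicit error term in the pinned distance theorem of \cite{OAI}, for a positive proportion of the pins.

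\subsection{Sharpness of results}
If $E$ is a square grid with $n$ points, then $\Delta(E)$ consists of integers less than $2n$. A product or quotient of $k$ copies therefore has at most $(2n)^k$ elements, so the exponent in Theorem \ref{main} is sharp. We do not claim that the error term is sharp. Some hypothesis such as admissibility is needed, since $\Delta(E)=\{0\}$ on an isotropic line.

For Theorem \ref{mainp}, let $q\equiv3\pmod 4$ and let $E$ consist of all pairs of polynomials in $\mathbb F_q[t]$ of degree at most $j$. Then $n=q^{2j+2}$ and $\sigma(E)=q^2$. Every nonzero distance is a scalar times one of at most $2q^{2j}$ monic polynomials. Hence the product in the theorem has at most $2^k\sigma^{1/2}(n/\sigma)^k$ elements, and the factor $\sigma^{-k}$ is correct up to $2^k\sigma^{1/2}$. The case $j=0$ is the subfield example of \cite{IKP}.

The results have two limitations. They are planar, and we do not obtain the bound $n^{2k/d-o(1)}$ that the grid suggests in $\mathbb R^d$. Also, $\sigma(E)=|E|$ when $E\subset\mathbb F_q^2$, so Theorem \ref{mainp} gives no new threshold for the Erd\H os--Falconer problem itself.

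\section{Proof of Theorem \ref{main}}

Adjoin $\sqrt{-1}$ to $\mathbb F$, and let $z$ and $w$ be the sum and the difference of the first coordinate and $\sqrt{-1}$ times the second. Then
$$\|x-y\|=(z(x)-z(y))(w(x)-w(y)),$$
and a set is admissible exactly when $z$ and $w$ are both injective on it.

Given subsets $Q_i\subset E_i$ with $|Q_i|\ge2$, choose independently, for each $i$, a uniformly random ordered pair $(x_i,y_i)$ of distinct points of $Q_i$. Put
$$t=\prod_{i=1}^k\|x_i-y_i\|^{e_i}.$$
The \emph{multiplicity} $r$ is the number of tuples $(y_1',\dots,y_k')\in\prod_i(Q_i\setminus\{x_i\})$ that give the same value $t$ with the same pins $x_i$. We shall prove that there are constants $\beta_k>0$ and $J_k$ such that, for $Q_i=E_i$,
\begin{equation}\label{goal}
\PP\left(\log r\le k\log\sigma+J_k\sqrt{\log n}\right)\ge\beta_k.
\end{equation}
In this section $\sigma=1$. We keep the letter so that the proof can be reused in Section \ref{secp}.

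The bound \eqref{goal} implies the theorem. Indeed, for at least a proportion $\beta_k/2$ of the tuples of pins, the conditional probability of this event is at least $\beta_k/2$. For such pins, $t$ takes at least $\frac12\beta_k\sigma^{-k}e^{-J_k\sqrt{\log n}}\prod_i(|E_i|-1)$ values. Constant factors can be absorbed in the exponential because $n\ge2$.

We may assume that $z$ and $w$ take values in a number field $K$. To see this, form the $\mathbb Q$-algebra generated by their values on the sets $E_i$ and by the inverses of the nonzero differences. Its quotient by a maximal ideal is a number field. Passing to this quotient keeps $z$ and $w$ injective on each $E_i$, and it can only increase multiplicities.

Normalize the places $v$ of $K$, with weights $\omega_v>0$, so that
$$\sum_v\omega_v\log|u|_v=0\qquad(u\in K^*).$$
At an archimedean place, $|\cdot|_v$ is the usual modulus in a complex embedding, and the archimedean weights add up to $1$. Put $\kappa_v=1$ if $v$ is archimedean and $\kappa_v=0$ otherwise.

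Let $Q$ be a subset of some $E_i$ with $|Q|\ge2$. Write $\mu$ for the uniform probability measure on $Q$, and $\mu_x$ for the one on $Q\setminus\{x\}$. Let $(x,y)$ be a uniformly random pair of distinct points of $Q$. For $\xi\in\{z,w\}$ define
$$U_{\xi,v}(x,y)=-\log|\xi(x)-\xi(y)|_v-\alpha_{\xi,v},$$
where the constant $\alpha_{\xi,v}$ is chosen so that $0$ is a median of $U_{\xi,v}$. Put
$$U_v=U_{z,v}+U_{w,v},\qquad m_v=\EE|U_{z,v}|+\EE|U_{w,v}|+\kappa_v,\qquad M(Q)=\sum_v\omega_vm_v.$$
Only finitely many terms of the last sum are nonzero.

A \emph{block} is a subset $B\subset Q$ with $2\le|B|<|Q|$. For every block,
\begin{equation}\label{pair}
\tfrac12\mu(B)^2\le\PP(x,y\in B)\le\mu(B)^2.
\end{equation}
We need three lemmas, which are proved in Section \ref{seclem}. Their implied constants are absolute. The first says that the traces of $v$-adic balls form a weighted design on $Q$, in which all pairs are covered equally.

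\begin{lemma}\label{blocks}
There are finite measures $\lambda_v$ on the set of blocks, almost all zero, with the following properties. Put $\lambda=\sum_v\omega_v\lambda_v$.
\begin{enumerate}
\item[(a)] The quantity $\lambda_v\{B:a,b\in B\}-U_v(a,b)$ is the same for all distinct $a,b\in Q$.
\item[(b)] The quantity $\lambda\{B:a,b\in B\}$ has the same value $\Lambda$ for all distinct $a,b\in Q$.
\item[(c)] $\displaystyle H:=\int\mu(B)^2(1-\mu(B))\,d\lambda\ll M(Q)$.
\end{enumerate}
\end{lemma}

The second says that a noisy observation of $U_v(x,y)$ nearly determines which blocks through $x$ contain $y$.

\begin{lemma}\label{conc}
Let $N$ be a real random variable independent of $(x,y)$. Let $\cF$ be a $\sigma$-algebra for which $x$ and $U_v(x,y)+N$ are measurable, and put $\nu(B)=\PP(y\in B\mid\cF)$. Then
$$\EE\int\one_{x\in B}\min\{\nu(B),1-\nu(B)\}^{3/4}\,d\lambda_v\ll m_v+\EE|N|.$$
\end{lemma}

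The third says that the two coordinates cannot cancel each other.

\begin{lemma}\label{nocancel}
Suppose that $|Q|\ge17$. Let $V_v$ be $U_v(x,y)$ minus a median of its conditional distribution given $x$. Then $\EE|V_v|\gg m_v$.
\end{lemma}

We prove \eqref{goal} by induction on $k$. For $k=0$ we have $r=1$, and we take $\beta_0=1$ and $J_0=0$. Let $k\ge1$ and put $\gamma=\beta_{k-1}$. We shall choose a small constant $\beta\in(0,1/2)$ and then a large constant $J$, both depending only on $k$. In the rest of this section, implied constants may depend on $k$ and $\gamma$, but not on $\beta$ or $J$. Set
$$L=J\sqrt{\log n},\qquad T=k\log\sigma+J_{k-1}\sqrt{\log n}+L,\qquad\tau=e^{-L/2},\qquad \theta=4\beta+\frac1L.$$
We may assume that $\tau\le1/2$ and $\theta\le\gamma/2$. Suppose, for a contradiction, that for $Q_i=E_i$ we have
\begin{equation}\label{false}
\PP(\log r\le T+L)<\beta.
\end{equation}

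\subsection{An extremal choice of the sets}
Let $g(s)=\min\{L,\max\{0,T+L-s\}\}$. This function is nonincreasing and $1$-Lipschitz. It equals $L$ for $s\le T$ and vanishes for $s\ge T+L$. Choose subsets $Q_i\subset E_i$ with $|Q_i|\ge2$ that minimize
$$\EE\,g(\log r)+\varepsilon\sum_{i=1}^k\log|Q_i|,\qquad\text{where }\varepsilon=\frac{\beta L}{k\log n}.$$
Comparing with $Q_i=E_i$ and using \eqref{false}, we get
\begin{equation}\label{small}
\EE\,g(\log r)\le2\beta L.
\end{equation}

Let $M=\max_iM(Q_i)$. The archimedean places give $M\ge1$, but below we use only that $M>0$. After relabelling, $M=M(Q_1)$. After inverting $t$ if necessary, $e_1=1$. From now on $Q=Q_1$, $\ell=|Q|$ and $(x,y)=(x_1,y_1)$, and the notation $\mu$, $U_v$, $\lambda$ refers to $Q$.

Let $\cF$ be generated by $x_1,\dots,x_k$ and $t$, and let $\nu$ be the conditional law of $y$ given $\cF$. Note that $r$ is $\cF$-measurable and that $\EE\,\nu=\mu$. Writing $U_v^{(i)}$ for the function $U_v$ attached to $Q_i$, put
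$$N_v=\sum_{i\ge2}e_iU^{(i)}_v(x_i,y_i).$$
Then $N_v$ is independent of $(x,y)$, and $U_v(x,y)+N_v$ differs from $-\log|t|_v$ by a constant. The choice of $Q_1$ gives
\begin{equation}\label{noise}
\sum_v\omega_v\EE|N_v|\le kM.
\end{equation}
Lemma \ref{conc} therefore yields
\begin{equation}\label{concsum}
\EE\int\one_{x\in B}\min\{\nu(B),1-\nu(B)\}^{3/4}\,d\lambda\ll M.
\end{equation}

Minimality has two consequences. First, small blocks carry little weight:
\begin{equation}\label{rare}
R:=\int_{\mu(B)<\tau}\mu(B)^2\,d\lambda\ll\frac{M}{\beta J^2}.
\end{equation}
To prove this, replace $Q$ by a block $B$. On the event $x,y\in B$, the multiplicity changes from $r$ to $r\nu(B)$. By minimality,
$$\varepsilon\log\frac1{\mu(B)}\le\EE\big[g(\log(r\nu(B)))\mid x,y\in B\big]-\EE\,g(\log r).$$
Multiply by $\PP(x,y\in B)$ and integrate with respect to $\lambda$. By Lemma \ref{blocks}(b),
$$\int\PP(x,y\in B)\,\EE\,g(\log r)\,d\lambda=\Lambda\,\EE\,g(\log r)=\int\EE\big[\one_{x,y\in B}\,g(\log r)\big]\,d\lambda.$$
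Since $g$ is $1$-Lipschitz, it follows that
$$\varepsilon\int\PP(x,y\in B)\log\frac1{\mu(B)}\,d\lambda\le\EE\int\one_{x,y\in B}\log\frac1{\nu(B)}\,d\lambda=\EE\int\one_{x\in B}\,\nu(B)\log\frac1{\nu(B)}\,d\lambda.$$
The right side is $O(M)$ by \eqref{concsum}, because $u\log(1/u)\ll\min\{u,1-u\}^{3/4}$ on $[0,1]$. The left side is at least $\varepsilon LR/4$ by \eqref{pair}. As $\varepsilon L=\beta J^2/k$, this proves \eqref{rare}.

Second, small multiplicities are unlikely at every single point. For each $a\in Q$,
\begin{equation}\label{regular}
\PP(\log r\le T\mid x=a)\le\theta,\qquad\PP(\log r\le T\mid y=a)\le\theta.
\end{equation}
Let $\mathcal A$ be the event that $a\notin\{x,y\}$, which has probability $1-2/\ell$. If $\ell\ge3$, deleting $a$ changes the multiplicity on $\mathcal A$ from $r$ to $r(1-\nu(a))$. Minimality gives
\begin{align*}
\Big(1-\frac2\ell\Big)\EE\,g(\log r)&\le\EE\big[\one_{\mathcal A}\,g(\log (r(1-\nu(a))))\big]\\
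&\le\EE\big[\one_{\mathcal A}\,g(\log r)\big]+\EE\Big[(1-\nu(a))\log\frac1{1-\nu(a)}\Big].
\end{align*}
The last term is at most $\EE\,\nu(a)=1/\ell$. By \eqref{small}, we obtain $\EE[\one_{\mathcal A^c}\,g(\log r)]\le(4\beta L+1)/\ell$. When $\ell=2$, this bound follows directly from \eqref{small}. Since $g=L$ on $(-\infty,T]$, we get \eqref{regular}.

We now use the induction hypothesis. Let $\cE$ be the event that the multiplicity formed from the factors $2,\dots,k$ alone is at most $e^{T-L}$. It is independent of $(x,y)$, and $\PP(\cE)\ge\gamma$. Split it as
$$\cG=\cE\cap\{\log r>T\},\qquad\cD=\cE\cap\{\log r\le T\}.$$
Once the pins, the value $t$ and the point $y$ are fixed, the product of the other factors is determined. So at most $e^{T-L}$ of the $r$ tuples have a given first entry and satisfy $\cE$. Hence
\begin{equation}\label{atoms}
\PP(\{y=a\}\cap\cG\mid\cF)\le e^{-L}\qquad(a\in Q).
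\end{equation}
By \eqref{regular}, $\PP(\cG)\ge\gamma/2$. Summing \eqref{atoms} over $a$ shows that $\ell\ge\gamma e^L/2$. In particular $\ell\ge17$ when $J$ is large.

For an event $\mathcal A$, define a random signed measure on $Q$ by
$$f_{\mathcal A}(a)=\PP(\{y=a\}\cap\mathcal A\mid\cF)-\PP(\mathcal A\mid\cF)\,\mu_x(a).$$
It has total mass zero, it vanishes at $x$, and $f_\cE=f_\cG+f_\cD$. The contradiction will come from estimating
$$D=\EE\int\one_{x\in B}\,|f_\cE(B)|\,d\lambda$$
from both sides.

\subsection{An upper bound of $D$}
We begin with a variance estimate for $f=f_\cG$. Since $f$ has total mass zero, Lemma \ref{blocks}(b) gives
$$\int\sum_{\substack{a,b\in B\\a\ne b}}f(a)f(b)\,d\lambda=\Lambda\sum_{a\ne b}f(a)f(b)=-\Lambda\sum_af(a)^2.$$
Consequently
\begin{equation}\label{identity}
\int_{\mu(B)\ge\tau}f(B)^2\,d\lambda=\sum_af(a)^2\Big(\lambda\{B:a\in B,\ \mu(B)\ge\tau\}-\Lambda\Big)-\int_{\mu(B)<\tau}\sum_{\substack{a,b\in B\\a\ne b}}f(a)f(b)\,d\lambda.
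\end{equation}
For any $b\ne a$, the bracket is at most $\lambda\{B:a\in B,\ b\notin B,\ \mu(B)\ge\tau\}$. Averaging over $b$, it is at most
$$2\int_{\mu(B)\ge\tau}\one_{a\in B}(1-\mu(B))\,d\lambda.$$
By \eqref{atoms}, $\EE f(a)^2\le e^{-L}/\ell+4/\ell^2\ll e^{-L}/\ell$. The expectation of the first term on the right of \eqref{identity} is therefore at most a constant times
$$e^{-L}\int_{\mu(B)\ge\tau}\mu(B)(1-\mu(B))\,d\lambda\le\frac{e^{-L}H}{\tau}\ll\tau M.$$
For the second term, the positive part of $f$ is at most $\nu$ and its negative part is at most $2\mu$. Thus the inner sum is at least $-4\nu(B)\mu(B)$, whose expectation is $-4\mu(B)^2$. We conclude that
\begin{equation}\label{variance}
\EE\int_{\mu(B)\ge\tau}f_\cG(B)^2\,d\lambda\ll R+\tau M.
\end{equation}

Next we show that
\begin{equation}\label{bad}
\EE\int\one_{x\in B}\,|f_\cD(B)|\,d\lambda\ll\theta M.
\end{equation}
For $a\ne b$, put $h(a,b,c)=\lambda\{B:a,b\in B,\ c\notin B\}$. This equals $\Lambda-\lambda\{B:a,b,c\in B\}$, so it depends only on the set $\{a,b,c\}$. The left side of \eqref{bad} is at most
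$$\EE\Big[\one_\cD\sum_c\mu_x(c)\int\one_{x\in B}\,|\one_{y\in B}-\one_{c\in B}|\,d\lambda\Big]=2\,\EE\Big[\one_\cD\sum_{c\notin\{x,y\}}\mu_x(c)\,h(c,x,y)\Big].$$
Let $d\ne c$. Separating the blocks according to whether they contain $d$ gives
$$h(c,x,y)\le h(c,x,d)+h(c,d,y)=h(c,x,d)+h(c,y,d).$$
After averaging over $d$, the last sum over $c$ is at most $G(x)+G(y)$, where
$$G(a)=\frac1{(\ell-1)^2}\sum_{c\ne a}\sum_{d\ne c}h(c,a,d).$$
The mean of $G$ over $Q$ is $\ell^{-1}(\ell-1)^{-2}\int|B|(|B|-1)(\ell-|B|)\,d\lambda\le4H$. By \eqref{regular}, $\EE[\one_\cD(G(x)+G(y))]\le8\theta H$. This proves \eqref{bad}.

Finally, let $B^*=B$ if $\mu(B)\le1/2$, and $B^*=Q\setminus B$ otherwise. Then $|f_{\mathcal A}(B^*)|=|f_{\mathcal A}(B)|$ for every event $\mathcal A$. Since $\cE$ is independent of $(x,y)$, we have $\EE[f_\cE(B^*)\mid x]=0$. Hence, by \eqref{bad},
$$D=2\,\EE\int\one_{x\in B}\,(f_\cE(B^*))_+\,d\lambda\le2\,\EE\int\one_{x\in B}\,(f_\cG(B^*))_+\,d\lambda+O(\theta M).$$
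We have $(f_\cG(B^*))_+\le\nu(B^*)$. So, by \eqref{pair}, the blocks with $\mu(B)<\tau$ contribute at most $R$ to the last expectation. By H\"older's inequality, the other blocks contribute at most
$$\left(\EE\int\one_{x\in B}\,\nu(B^*)^{3/4}\,d\lambda\right)^{4/5}\left(\EE\int_{\mu(B)\ge\tau}f_\cG(B)^2\,d\lambda\right)^{1/5}.$$
To estimate the first factor, use
$$\nu(B^*)^{3/4}\le\min\{\nu(B),1-\nu(B)\}^{3/4}+2\nu(B^*)$$
and
$$\EE[\one_{x\in B}\,\nu(B^*)]=\PP(x\in B,\ y\in B^*)\le4\mu(B)^2(1-\mu(B)).$$
By \eqref{concsum} and Lemma \ref{blocks}(c), the first factor is $O(M^{4/5})$. Together with \eqref{variance}, this gives
\begin{equation}\label{upper}
D\ll R+\theta M+M^{4/5}(R+\tau M)^{1/5}.
\end{equation}

\subsection{A lower bound of $D$}
Write $D=\sum_v\omega_vD_v$, where $D_v$ is defined with $\lambda_v$ in place of $\lambda$. Fix $v$, and let $\overline U_v(x)=\EE[U_v(x,y)\mid x]$. If $\psi$ is $\cF$-measurable and $|\psi|\le1$, then Lemma \ref{blocks}(a) gives
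\begin{equation}\label{test}
\EE\big[\one_\cE\,\psi\,(U_v(x,y)-\overline U_v(x))\big]=\EE\Big[\psi\sum_{a\ne x}f_\cE(a)U_v(x,a)\Big]=\EE\Big[\psi\int\one_{x\in B}\,f_\cE(B)\,d\lambda_v\Big]\le D_v.
\end{equation}
Let $V=V_v$ be as in Lemma \ref{nocancel}, and let $\rho>4\EE|N_v|/\gamma$. We take
$$\psi=\max\{-1,\min\{1,(V+N_v)/\rho\}\},$$
which is $\cF$-measurable.

Condition on $x$ and on all the pairs $(x_i,y_i)$ with $i\ge2$. This fixes $N_v$ and decides whether $\cE$ occurs. The left side of \eqref{test} is the expectation of $\one_\cE$ times the conditional covariance of $V$ and $\psi$. This covariance is half the conditional mean of $(V-V')(\psi-\psi')$, where the primes refer to an independent choice of $y$. The product is never negative, because $\psi$ is a nondecreasing function of $V$.

Suppose that $|N_v|\le\rho/2$. Given $V$, we have $VV'\le0$ with probability at least $1/2$, since $0$ is a conditional median. In that case
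$$(V-V')(\psi-\psi')\ge|V|\min\{|V|/\rho,1/2\}\ge\delta(|V|-\delta\rho)$$
for every $0<\delta\le1/2$. By Markov's inequality, the event $\cE\cap\{|N_v|\le\rho/2\}$ has probability at least $\gamma/2$, and it is independent of $(x,y)$. Therefore
$$D_v\ge\frac\gamma8\,\EE\big[|V|\min\{|V|/\rho,1/2\}\big]\ge\frac{\gamma\delta}8\big(\EE|V|-\delta\rho\big).$$
Let $\rho$ decrease to $4\EE|N_v|/\gamma$ and sum over $v$. By Lemma \ref{nocancel} and \eqref{noise}, there is an absolute constant $c>0$ such that
$$D\ge\frac{\gamma\delta}8\Big(c-\frac{4\delta k}\gamma\Big)M.$$
Taking $\delta=\min\{1/2,c\gamma/(8k)\}$, we obtain
\begin{equation}\label{lower}
D\gg M.
\end{equation}

\subsection{Complete proof of Theorem \ref{main}}
Combine \eqref{rare}, \eqref{upper} and \eqref{lower}, and divide by $M$. This gives
$$1\ll\frac1{\beta J^2}+\beta+\frac1L+\Big(\frac1{\beta J^2}+e^{-L/2}\Big)^{1/5}.$$
The implied constant depends only on $k$, and $L\ge J\sqrt{\log2}$. The inequality fails if we choose $\beta$ small and then $J$ large. Hence \eqref{false} is false, and \eqref{goal} holds with $\beta_k=\beta$ and $J_k=J_{k-1}+2J$. This completes the induction and the proof of Theorem \ref{main}.

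\section{Proof of Theorem \ref{mainp} and Corollary \ref{cor}}\label{secp}

For Theorem \ref{mainp}, it again suffices to prove \eqref{goal}. Let $K\subset\overline{\mathbb F}$ be the field generated over $\overline{\mathbb F}_p$ by the values of $z$ and $w$ on the sets $E_i$. If $K=\overline{\mathbb F}_p$, then $|E_i|\le\sigma$ for all $i$, so $r\le\sigma^k$ and we are done.

Otherwise $K$ is the function field of a normal projective variety over $\overline{\mathbb F}_p$. For each prime divisor $v$, put $|u|_v=e^{-\operatorname{ord}_vu}$ and $\omega_v=\deg v$. These absolute values are nonarchimedean and satisfy the product formula. An element with $|u|_v=1$ for all $v$ lies in $\overline{\mathbb F}_p$. For these facts see \cite[Chapter 2, \S3]{Lang}.

Lemmas \ref{blocks}--\ref{nocancel} hold in this setting, with $\kappa_v=0$ for all $v$. We run the induction of Section 2 over this fixed field $K$. The existence of an archimedean place was used there only to ensure that $M>0$.

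Suppose then that $M=0$ for the extremal sets $Q_i$. For each $i$, $\xi$ and $v$, the number $|\xi(a)-\xi(b)|_v$ is the same for all distinct $a,b\in Q_i$. So all ratios of differences of $z$ on $Q_i$ lie in $\overline{\mathbb F}_p$, and the same is true of $w$. Thus $Q_i$ lies in the image of $\overline{\mathbb F}{}_p^2$ under a map $(z,w)\mapsto(z_0+sz,w_0+s'w)$ with $ss'\ne0$. This map is a similarity, so $|Q_i|\le\sigma$. It follows that $r\le\sigma^k$ and $g(\log r)=L$ identically, which contradicts \eqref{small}. Hence $M>0$, and Theorem \ref{mainp} follows.

\medskip

We turn to Corollary \ref{cor}. Let $Y=\Delta(E)\setminus\{0\}$. The Pl\"unnecke--Ruzsa inequality \cite[\S6.5]{TV} states that, for nonempty finite subsets $X,Y$ of an abelian group, the $k$-fold product of $Y$ has at most $(|XY|/|X|)^k|X|$ elements. With Theorem \ref{main}, this gives
$$\frac{|XY|}{|X|}\ge n^{1-c/k}e^{-(C_k/k)\sqrt{\log n}}.$$
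Choosing $k>2c/\varepsilon$ proves the first assertion of (i). For the second, take $X=Y^{-1}$ and $c=2$, and decrease $\varepsilon$.

For (ii), apply Theorem \ref{main} with $E_i=A\times\{0\}$ and $e_i=1$. Every element of the resulting product set is the square of an element of $(A-a_1)\cdots(A-a_k)$, where $x_i=(a_i,0)$.

\section{Proof of Lemmas \ref{blocks}, \ref{conc} and \ref{nocancel}}\label{seclem}

Except where the product formula is used, we work at a single place $v$. We write $\kappa=\kappa_v$, $U_\xi=U_{\xi,v}$ and $U=U_v$. The triangle inequality will be used in the form $|u+u'|_v\le2^\kappa\max\{|u|_v,|u'|_v\}$.

\begin{proof}[Proof of Lemma \ref{blocks}]
Fix $\xi\in\{z,w\}$. If $v$ is nonarchimedean, let $\lambda_{\xi,v}(\{B\})$ be the measure, with respect to $d\rho/\rho$, of the set of $\rho>0$ for which $B$ is a class of the equivalence relation $|\xi(a)-\xi(b)|_v\le\rho$. If $v$ is archimedean, regard $\xi(Q)$ as a subset of $\mathbb C$. Let $\lambda_{\xi,v}(\{B\})$ be the measure, with respect to $dc\,d\rho/(\pi\rho^3)$, of the set of $(c,\rho)\in\mathbb C\times(0,\infty)$ with $\{a\in Q:|\xi(a)-c|\le\rho\}=B$. Put $\lambda_v=\lambda_{z,v}+\lambda_{w,v}$. This measure vanishes at every nonarchimedean place where all differences are units.

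For $x\in Q$ and $s\in\mathbb R$, let $B_s(x)$ be the set of points of $Q$ that $\xi$ maps into a closed ball of radius $e^{-s-\alpha_{\xi,v}}$ containing $\xi(x)$. In the nonarchimedean case this ball is unique. In the archimedean case we choose its centre uniformly among the possible centres. If $\Psi$ is a function on subsets of $Q$ that vanishes at $\{x\}$ and at $Q$, then by construction
\begin{equation}\label{levels}
\int\one_{x\in B}\,\Psi(B)\,d\lambda_{\xi,v}=\int_{\mathbb R}\EE\,\Psi(B_s(x))\,ds.
\end{equation}
For $a\ne x$ we have $\PP(a\in B_s(x))=\phi(s-U_\xi(x,a))$. In the nonarchimedean case $\phi=\one_{(-\infty,0]}$. In the archimedean case $\pi\phi(s)$ is the area common to two unit discs whose centres are at distance $e^s$. In both cases
\begin{equation}\label{phi}
\phi(s)=0\quad(s>\kappa\log2),\qquad 1-\phi(s)\le\kappa e^s\quad(s\le0).
\end{equation}
It follows from \eqref{levels} and \eqref{phi} that, for $a,b\ne x$,
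\begin{equation}\label{triple}
\lambda_{\xi,v}\{B:x,a\in B,\ b\notin B\}\le|U_\xi(x,a)-U_\xi(x,b)|+2\kappa.
\end{equation}
Every block contains two points and omits a third, so $\lambda_v$ is finite. Now average \eqref{triple} over distinct $x,a$ and over all $b\in Q$, noting that the left side is zero when $b=x$. By \eqref{pair}, we get
$$\int\mu(B)^2(1-\mu(B))\,d\lambda_v\ll m_v.$$
Summing over $v$ proves (c).

Next apply \eqref{levels} to $\Psi(B)=\one_{a\in B}-\one_{b\in B}$. This gives
\begin{align*}
\lambda_{\xi,v}\{B:x,a\in B\}-\lambda_{\xi,v}\{B:x,b\in B\}&=\int_{\mathbb R}\big(\phi(s-U_\xi(x,a))-\phi(s-U_\xi(x,b))\big)\,ds\\
&=U_\xi(x,a)-U_\xi(x,b).
\end{align*}
The quantity in (a) is thus symmetric in its two points and unchanged when one of them is moved, so it is constant. By the product formula, $\sum_v\omega_vU_v(a,b)$ does not depend on the pair. Hence (a) implies (b).
\end{proof}

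\begin{proof}[Proof of Lemma \ref{conc}]
Put $m=m_v+\EE|N|$, so that $m\ge\kappa$. If $m=0$, then $\lambda_v=0$ by \eqref{triple}. So assume that $m>0$.

We first show that, for $u\ge3m/2$,
\begin{equation}\label{mixed}
\PP(U_z\ge u,\ U_w\le-u)\le2(2m/u)^{3/2},
\end{equation}
and likewise with $z$ and $w$ exchanged. Note that $\kappa\log2\le u/2$. Choose $x_0\in Q$ such that the mean of $|U_w(x_0,\cdot)|$ over $Q\setminus\{x_0\}$ is at most $m$. The set
$$O=\{a\ne x_0:U_w(x_0,a)\le-u/2\}$$
has $\mu(O)\le2m/u$. By the triangle inequality, $U_w(x,y)\le-u$ forces $x\in O$ or $y\in O$.

Now fix any point $a$, and suppose that exactly $j$ points $b\neq a$ satisfy $U_z(a,b)\ge u$. These points, together with $a$, have $U_z\ge u/2$ on every pair. By Markov's inequality,
$$\left(\frac j{|Q|-1}\right)^2\le\frac{j(j+1)}{|Q|(|Q|-1)}\le\frac{2m}u.$$
So, given either endpoint of the pair $(x,y)$, the event $U_z\ge u$ has probability at most $(2m/u)^{1/2}$. This proves \eqref{mixed}. By independence, we also have
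\begin{equation}\label{indep}
\PP(|U_z|\ge u,\ |N|\ge u)\le(m/u)^2.
\end{equation}

By symmetry it suffices to prove the lemma with $\lambda_{z,v}$ in place of $\lambda_v$. Put $S=U_z+U_w+N$ and $\Psi(B)=\min\{\nu(B),1-\nu(B)\}^{3/4}$. We use \eqref{levels}, choosing the balls $B_s=B_s(x)$ with fresh randomness. The levels with $|s|\le\max\{3|S|,6m\}$ contribute $O(m)$ in expectation, because $\Psi\le1$ and $\EE|S|\le m$.

Let $|s|>6m$ and put $u=|s|/4$. Suppose first that $s>0$. Since $S$ is $\cF$-measurable, Jensen's inequality gives
$$\EE\big[\one_{3|S|<s}\,\Psi(B_s)\big]\le\PP(y\in B_s,\ 3|S|<s)^{3/4}.$$
On the event on the right, \eqref{phi} shows that $U_z\ge5s/6$, and therefore $U_w+N<-s/2$. Thus $U_z\ge u$, and either $|N|\ge u$ or $U_w\le-u$. By \eqref{mixed} and \eqref{indep}, the probability is $O((m/s)^{3/2})$.

If $s<0$, we have instead
$$\EE\big[\one_{3|S|<|s|}\,\Psi(B_s)\big]\le\PP(y\notin B_s,\ 3|S|<|s|)^{3/4}.$$
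By \eqref{phi}, the part of this event where $U_z\ge-5|s|/6$ has probability at most $\kappa e^{-|s|/6}$, which is $O((m/|s|)^{3/2})$. On the remaining part $U_w+N>|s|/2$. There $U_z\le-u$, and either $|N|\ge u$ or $U_w\ge u$. The probability is again $O((m/|s|)^{3/2})$.

The levels not yet counted therefore contribute at most a constant times $\int_{6m}^\infty(m/s)^{9/8}\,ds\ll m$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{nocancel}]
Let $x$ be uniform in $Q$. Given $x$, let $y$ and $y'$ be independent with law $\mu_x$. Put
$$\eta=\EE|U(x,y)-U(x,y')|,$$
so that $\eta\le2\EE|V_v|$. We must show that $m_v\ll\eta$.

Consider a triangle of three distinct points. For a function on its edges, let $\operatorname{osc}$ denote the largest value minus the smallest. By the triangle inequality, the two smallest values of $U_\xi$ differ by at most $\kappa\log2$. Choose edges $I_z$ and $I_w$ at which $U_z$ and $U_w$ are largest, and an edge $I$ different from both. Then
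$$U_z(I_z)-U_z(I)\ge\operatorname{osc}U_z-\kappa\log2,\qquad U_w(I_z)-U_w(I)\ge-\kappa\log2.$$
Adding these gives $\operatorname{osc}U_z\le\operatorname{osc}U+2\kappa\log2$. Averaging over triangles, we obtain
$$\EE|U_z(x,y)-U_z(x,y')|\ll\eta+\kappa.$$
Let $(x',y'')$ be an independent copy of $(x,y)$. Since $0$ is a median of $U_z$,
$$\EE|U_z|\le\EE|U_z(x,y)-U_z(x',y'')|\le2\,\EE|U_z(x,y)-U_z(x,y')|.$$
For the last step, pass through the pair $(x,x')$ when $x\ne x'$. The same argument applies to $w$. Hence $m_v\ll\eta+\kappa$, which proves the lemma when $v$ is nonarchimedean.

It remains to show that $\eta\gg1$ when $v$ is archimedean. For any $17$ distinct points of $Q$, consider the matrix with entries
$$|z(a)-z(b)|_v^2\,|w(a)-w(b)|_v^2.$$
It is the entrywise product of two matrices of rank at most $4$, so it is singular. Its diagonal is zero, and its other entries are a fixed multiple of $e^{-2U(a,b)}$. The $17\times17$ matrix with zeros on the diagonal and ones elsewhere is invertible, and so is every matrix close enough to it. Therefore the oscillation of $U$ over the pairs of our $17$ points is at least an absolute positive constant. This oscillation is at most the sum of $|U(a,b)-U(a,c)|$ over all triples of distinct points among the $17$. When the points are chosen uniformly at random, that sum has expectation $O(\eta)$. Thus $\eta\gg1$.
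\end{proof}

\end{document}
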